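\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{Main Theorem}{Main Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\bbE}{\mathbb{E}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Err}{\mathrm{Err}}
\newcommand{\e}{\varepsilon}
\newcommand{\g}{\gamma}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator*{\avg}{avg}

\begin{document}

\title{The Structure of Random Fields Invariant under a Thin Group}
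\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Suppose that the law of a stationary random field on $\Z^d$ is invariant
under a Zariski dense subgroup of $\SL_d(\Z)$, however thin. We prove that
the field is obtained by independent sampling from a field whose ergodic
components are pro-nilsystems. In particular, if it is weakly mixing then
it is i.i.d. We deduce a multiple ergodic theorem along random matrix
products, and a Szemer\'edi theorem in which the pattern is twisted by a
single element of the group.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Historical background.}
A stationary process $(X_n)_{n\in\Z}$ is \emph{strongly stationary} if
$(X_{kn})_{n\in\Z}$ has the same law for every $k\in\N$. The notion goes
back to Furstenberg and Katznelson (\cite{FK2}), who used it to reduce
recurrence problems to processes with extra symmetry. Jenvey (\cite{Je})
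showed that the ergodic examples are Bernoulli. The general case was
settled in \cite{Fr}:

\begin{theorem}[{\bf Frantzikinakis}]\label{T:Fr}
The ergodic components of a strongly stationary process are almost surely
direct products of a Bernoulli system and a pro-nilsystem.
\end{theorem}

This theorem of de Finetti type later played an important role in the study
of the M\"obius function (\cite{FH}). Recently Fr\k{a}czyk and Machado
(\cite{FM}) proved an analogue for stationary random subsets of $\Z^d$,
$d\geq3$, that are invariant under the whole of $\SL_d(\Z)$.

How much symmetry does such a conclusion need? For Gaussian processes the
question is about invariant measures on a torus. Thus for the dilations by
$2$ and $3$ it contains Furstenberg's conjecture. For noncommuting matrices
this linear part of the problem was solved in \cite{BFLM} and \cite{BQ1}:

\begin{theorem}[{\bf Bourgain, Furman, Lindenstrauss, Mozes; Benoist,
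Quint}]\label{T:linear}
A nonatomic probability measure on $\T^d$ that is invariant under a Zariski
dense subgroup of $\SL_d(\Z)$ is the Lebesgue measure.
\end{theorem}

The group here may be \emph{thin}, that is, of infinite index. Its orbits
in $\Z^d$ can be very sparse, and it need not contain unipotent elements.
There are then no progressions or polynomial curves along which to apply
van der Corput's lemma. We prove the nonlinear theorem for all these
groups (Theorems \ref{T:structure}, \ref{T:averages} and
\ref{T:recurrence}):

\begin{Main Theorem}
Let $d\geq2$, and let $\Gamma\subset\SL_d(\Z)$ be a strongly irreducible
semigroup that contains a proximal element, for instance a Zariski dense
one.

(i) Every $\Gamma$-invariant stationary field on $\Z^d$ has the law of
$(\Phi(Y_v,U_v))_{v\in\Z^d}$. Here $Y$ is a $\Gamma$-invariant stationary
field almost all of whose ergodic components are pro-nilsystems, and $U$ is
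an i.i.d.\ field independent of $Y$. In particular, a weakly mixing
$\Gamma$-invariant field is i.i.d.

(ii) Let $(\g_n)$ be a positive random walk on $\Gamma$ (Definition
\ref{D:positive}; such walks always exist). In every $\Z^d$-system, the
maximal pro-nilfactor is characteristic for the Ces\`aro averages of the
correlations $\int\prod_{v\in F}T^{\g_nv}f_v$, for every finite
$F\subset\Z^d$.

(iii) Suppose that $\Gamma$ is Zariski dense. If $E\subset\Z^d$ has
positive upper Banach density and $m\in\N$, then there is $q\in\N$ such that
for every $F\subset\Z^d$ with $|F|=m$ we have $x+q\g F\subset E$ for some
$x\in\Z^d$ and $\g\in\Gamma$.
\end{Main Theorem}

In particular, the theorem covers every subgroup of $\SL_2(\Z)$ that is not
virtually cyclic. For cyclic groups (i) is false (Section
\ref{SS:examples}). For $\Gamma=\SL_d(\Z)$, $d\geq3$, the description of the
nilpotent part in \cite{FM} is finer than ours. Our proof uses the
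quantitative form of Theorem \ref{T:linear} and does not reprove it.

The point of (iii) is that $q$ does not depend on $F$. Bj\"orklund and
Bulinski (\cite{BB}) proved such a statement, for a larger class of groups,
when each point of $F$ may be moved by its own matrix. Their version needs
only two-point correlations. For results with a single matrix from the full
group $\SL_d(\Z)$ see \cite{CS} and the references there.

\subsection{Format of the paper.}
Section 2 collects the tools, and Section 3 contains definitions and
examples.

The idea of the proof is to maximize a correlation that the pro-nilfactor
does not explain. The maximizing functions satisfy a nonlinear equation.
Because the random walk is self-similar, the equation holds at all scales
at once.

In Section 4 we show that the sum of boundedly many random orbit points has
bounded density. In Section 5 we deduce that a solution of the equation on
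a ball determines the solution on a larger ball, up to very little
information and with no loss of accuracy.

In Section 6 we conclude that the maximizing functions have very small
entropy. They can therefore be predicted along generic arithmetic
progressions, which gives a contradiction. Section 7 contains the
applications to arbitrary systems.

\section{Preliminaries}

Vectors are columns and linear forms are rows. We write $e(t)=e^{2\pi it}$
and $[M]=\{1,\dots,M\}$, and $B(R)$ is the set of $y\in\Z^d$ with
$|y|\leq R$. The positive constants $c,C$ and those implied by
$\lesssim,\asymp$ may change from line to line. Systems are not assumed
ergodic. A \emph{pro-nilsystem} is an inverse limit of nilsystems, with no
bound on the step.

\subsection{Host--Kra factors.}
For a $\Z^d$-system let $\cZ_k$ be the Host--Kra factor of order $k$. A
bounded function is orthogonal to it exactly when its Host--Kra seminorm of
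order $k+1$ vanishes. Put $\cZ=\bigvee_k\cZ_k$ and
$\Pi f=\bbE(f|\cZ)$. For $f\colon[M]^d\to\mathbb{C}$, extended by zero, put
$$
\|f\|_{U^k(M)}^{2^k}=M^{-d(k+1)}\sum_{y,h_1,\dots,h_k\in\Z^d}\
\prod_{\omega\in\{0,1\}^k}\mathsf{C}^{|\omega|}f(y+\omega\cdot h),
$$
where $\mathsf{C}$ is complex conjugation. These norms increase with $k$ up
to constants. We use the following facts (\cite{HK}, \cite{Gr}, \cite{JM},
\cite{TZ}).

(Z1) The function $\bbE(f|\cZ_k)$ can be computed on each ergodic
component, or in any factor on which $f$ is measurable. It does not change
if the action is composed with an automorphism of $\Z^d$. The factor
$\cZ_k$ of an action is contained in that of every subaction.

(Z2) On almost every ergodic component, $\cZ$ is a pro-nilsystem.

(Z3) Let $f_0$ be real and bounded with $\Pi f_0=0$. Then
$\Pi(f_0\otimes f_0)=0$ in the product system. For bounded $f_i$, distinct
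integers $a_i$, and every $k$, as $M\to\infty$,
$$
\avg_{n\in B(M)}\Big|\int\prod_iT^{a_in}f_i\Big|\to0,\qquad
\int\big\|(f_0(T^yx))_{y\in[M]^d}\big\|_{U^k(M)}\,dx\to0.
$$

(Z4) (Tao and Ziegler.) For subgroups $H,H'$ of the acting group,
$\cZ_k(H)\cap\cZ_{k'}(H')\subset\cZ_{k+k'}(H+H')$.

\subsection{Anti-uniform functions.}
Let $k\geq2$. A real function $D$ on $[M]^d$ is
\emph{$(k,A)$-anti-uniform} if $|D|\leq A$ and
$|\avg fD|\leq A\|f\|_{U^k(M)}$ for all $f$. We use the same term on
translates of $[M]^d$. We write $\dist$ for the normalized $\ell^1$
distance.

\begin{lemma}\label{L:net}
For $M\geq2$, the $(k,A)$-anti-uniform functions on $[M]^d$ have a
$\delta$-net with at most $M^C$ elements, where $C=C(d,k,A,\delta)$.
\end{lemma}
\begin{proof}
We use the duality argument of \cite{Go}. The map
$y\mapsto\sum y_i(4M)^{i-1}$ preserves parallelepipeds, and it identifies
$[M]^d$ with a set of density $\gtrsim1$ in an interval. So the inverse
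theorem of Green, Tao and Ziegler (\cite{GTZ}) gives $c>0$ and a symmetric
family $\mathcal N$ of real nilsequences of bounded complexity with the
following property. Every real $f$ with $|f|\leq1$ and
$\|f\|_{U^k(M)}\geq\delta/A$ has correlation at least $c$ with a member of
$\mathcal N$.

Suppose that an anti-uniform $D$ is at distance more than $\delta$ from the
convex hull of $(A/c)\mathcal N$. By the Hahn--Banach theorem there is $f$
with $|f|\leq1$ and
$\avg fD>\delta+(A/c)\sup_{g\in\mathcal N}\avg fg$. Then
$\|f\|_{U^k(M)}\geq\delta/A$, hence $\avg fD>A$, which is absurd.

By random sampling, each element of the convex hull is close to an average
of boundedly many elements of $(A/c)\mathcal N$. Finally, $\mathcal N$ has
nets of polynomial size. Indeed, its members are Lipschitz functions of
polynomial orbits, whose coefficients can be reduced modulo the lattice and
then rounded to precision $M^{-C}$.
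\end{proof}

\begin{lemma}\label{L:dual}
Let $I\subset[-\ell,\ell]$ be a nonempty set of nonzero integers, and let
$G_i\colon\Z^d\to[-1,1]$ for $i\in I$. Let $\varpi$ be a real function
supported in $B(AN)$ with $|\varpi|\leq AN^{-d}$, and put
$$D(y)=\sum_n\varpi(n)\prod_{i\in I}G_i(y+in).$$
If $\g$ is an integer matrix with $\|\g\|M\leq AN$, then $y\mapsto D(\g y)$
is $(2\ell+1,A')$-anti-uniform on $[M]^d$, where $A'=A'(d,\ell,A)$.
\end{lemma}
\begin{proof}
Write $n=n'+\g z$ and average over $z\in[M]^d$. Only $O(N^d)$ values of
$n'$ contribute. For each of them we must bound an average of
$f(y)\varpi(n'+\g z)\prod_iG_i(in'+\g(y+iz))$. The forms $y$, $z$, $y+iz$
are pairwise nonproportional. So the generalized von Neumann inequality
(\cite{GT1}) bounds this average by $O(N^{-d}\|f\|_{U^{2\ell+1}(M)})$.
\end{proof}

\subsection{Sampling.}
The first part of the next proof is the usual nearest neighbour argument of
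learning theory. We write $[t]_\delta$ for $t$ rounded towards zero to a
multiple of $\delta$.

\begin{lemma}\label{L:sampling}
Let $(Y(z))_{z\in\Z^s}$ be a stationary field with values in $[-1,1]$, and
let $0<\delta<1$. Suppose that a finite set $\C\subset[-1,1]^\ell$ satisfies
$$\bbE\dist\big((Y(ie_j))_{i\in[\ell]},\C\big)\leq\delta$$
for each basis vector $e_j$. If $\ell/(\log2|\C|)^s$ is large enough in terms
of $s$ and $\delta$, then there are a nonempty set
$I\subset[-\ell,\ell]\setminus\{0\}$ and a function $\Phi$ with values in
$[-1,1]$ such that
$$
\bbE\big|Y(0)-\Phi\big(([Y(i,\dots,i)]_\delta)_{i\in I}\big)\big|
\lesssim_s\delta.
$$
\end{lemma}
\begin{proof}
Let $V$ be a random vector with $\bbE\dist(V,\C)\leq\delta$, and let
$V^*\in\C$ be nearest to it. Take an independent random sample $J$ of
$m=\lceil\delta^{-2}\log2|\C|\rceil$ indices, and write $\dist_J$ for the
distance on the sample. By Hoeffding's inequality, the maximum of
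$|\dist-\dist_J|$ over pairs in $\C$ has expectation $O(\delta)$. Given
values $V'$ on $J$, let $\hat V\in\C$ be nearest to $V'$ on $J$. Then
$\dist_J(V^*,\hat V)\leq2\dist_J(V^*,V)+2\dist_J(V,V')$, so
\begin{equation}\label{E:decode}
\bbE\dist(V,\hat V)\lesssim\delta+\bbE\dist_J(V,V').
\end{equation}

Take independent samples $J_1,\dots,J_s$, and start from the rounded values
of $Y$ on $J_1\times\dots\times J_s$. Apply \eqref{E:decode} to the lines in
the first direction, then to those in the second, and so on. This recovers
$Y$ on $[\ell]^s$ with mean error $O_s(\delta)$. Fix samples for which this
bound holds. There are at most $(3/\delta)^{m^s}$ possible outcomes.

Restrict the outcomes to the segments $\{z+(i,\dots,i):i\leq\ell/2\}$ with
$z\in[\ell/2]^s$. The field has the same law on all these segments. So
$(Y(i,\dots,i))_{i\leq\ell/2}$ is within mean distance $O_s(\delta)$ of a
set with at most $\ell^s(3/\delta)^{m^s}$ elements. Apply \eqref{E:decode}
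once more, with rounded values and a sample of size at most $\ell/8$. Some
index outside a suitable sample is then predicted with mean error
$O_s(\delta)$. Translate this index to $0$.
\end{proof}

\subsection{Positive random walks.}
A semigroup is \emph{strongly irreducible} if it preserves no finite union
of proper nonzero subspaces of $\R^d$. A matrix is \emph{proximal} if it has
a simple eigenvalue that exceeds all the others in modulus. Zariski dense
subsemigroups of $\SL_d(\R)$ are strongly irreducible and contain proximal
elements (\cite{BQ}). Given a probability measure $\mu$ on $\SL_d(\Z)$, we
put $\g_n=g_1\cdots g_n$, where the $g_i$ are independent with law $\mu$.

\begin{definition}\label{D:positive}
A finitely supported $\mu$ and its walk are \emph{positive} if the support
generates a strongly irreducible semigroup and, in some basis of $\R^d$,
consists of matrices with positive entries. The inequalities $v>0$ and
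$u\geq0$ for columns and rows refer to coordinates in this basis.
\end{definition}

\begin{lemma}\label{L:positive}
A semigroup $\Gamma$ as in the Main Theorem contains the support of a
positive measure. If $\Gamma$ is Zariski dense, the support can be chosen to
generate a Zariski dense semigroup.
\end{lemma}
\begin{proof}
Take a proximal $a\in\Gamma$ with positive top eigenvalue. Let $x$ and
$\phi$ be corresponding right and left eigenvectors with $\phi x=1$. Choose
a basis in which both are positive. If $\phi hx>0$, then $a^nha^n$ has
positive entries for large $n$.

Let $G$ and $H$ be the Zariski closures of $\Gamma$ and of the semigroup
$\Gamma_+$ of its positive elements. Both are groups. Then $H$ contains $a$,
and hence every $h\in\Gamma$ with $\phi hx>0$. If $\phi hx<0$ and
$\phi h'x<0$, then $H$ contains $ha^nh'$ for all large $n$, and hence
$hh'$. So $G$ is covered by $H$, one translate of $H$, and the set
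$\{\phi hx=0\}$. The identity component $G^0$ is irreducible and does not
lie in the last set. Therefore $G^0\subset H$.

Choose a finitely generated subsemigroup of $\Gamma_+$ whose closure $H_1$
has maximal dimension. Every element of $\Gamma_+$ normalizes $H_1^0$ and
has finite order modulo it. Rational torsion points of $H/H_1^0$ have
bounded order, so this group is finite. Thus $H_1^0=G^0$, and the
subsemigroup is strongly irreducible.
\end{proof}

Let $\mu$ be positive. All entries of a nonempty product $\g$ of elements of
the support are $\asymp\|\g\|$. By Birkhoff's contraction theorem, a product
of length $n$ maps the positive cone into a cone of aperture $O(e^{-cn})$.
In particular the entries tend to infinity uniformly. Passing to a
convolution power of $\mu$, we can arrange that
\begin{equation}\label{E:two}
\text{all entries of all matrices in the support of $\mu$ are at least $2$.}
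\end{equation}
The images of the cone under $\g_n$ shrink to the direction of a random unit
vector $\xi$. By a theorem of Guivarc'h (\cite{BQ}, Chapter 14), for every
unit row $l$,
\begin{equation}\label{E:holder}
\bbP(|l\xi|\leq\eta)\lesssim\eta^c.
\end{equation}
The same facts hold for the transposed matrices. We also need Theorem A of
\cite{BFLM} (see \cite{HS} for an extension), applied to the transposed
walk.

\begin{theorem}[{\bf Bourgain, Furman, Lindenstrauss, Mozes}]\label{T:BFLM}
Let $\mu$ be positive and $v\in\Z^d\setminus\{0\}$. There are $c,C>0$ with
the following property. If $\zeta\in\T^d$, $0<t<1/2$, $n\geq C\log(1/t)$ and
$|\bbE\,e(\zeta\g_nv)|\geq t$, then $\zeta$ is within $e^{-cn}$ of a rational
point with denominator at most $t^{-C}$.
\end{theorem}

\section{Invariant fields}

\subsection{Definitions.}
Let $\Lambda$ be a compact metric space. For $x\in\Lambda^{\Z^d}$ put
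$(T^vx)(y)=x(y+v)$ and $(x\circ\g)(y)=x(\g y)$. A \emph{stationary field} is
a $T$-invariant probability measure $\lambda$ on $\Lambda^{\Z^d}$.

\begin{definition}
A stationary field $\lambda$ is \emph{$\Gamma$-invariant} if it is preserved
by $x\mapsto x\circ\g$ for all $\g\in\Gamma$. It is \emph{$\mu$-strongly
stationary} if $x\circ g$ has law $\lambda$ when $(x,g)$ has law
$\lambda\times\mu$.
\end{definition}

The second notion is weaker when $\mu$ is supported on $\Gamma$. It is the
one needed for recurrence, since $\Gamma$ is not amenable. For a
$\mu$-strongly stationary field, let $\F$ be the algebra of bounded real
functions with $f(x\circ g)=f(x)$ for $\lambda\times\mu$-almost all $(x,g)$.
It contains the bounded real functions of $x(0)$.

\begin{lemma}\label{L:F}
If $f\in\F$ then $\Pi f\in\F$.
\end{lemma}
\begin{proof}
On the space of pairs consider the actions $(T^vx,g)$ and $(T^{gv}x,g)$. By
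(Z1) they have the same projection $\Pi$. The map $(x,g)\mapsto x$ is a
factor map for the first action, and $(x,g)\mapsto x\circ g$ is one for the
second. So the projection of $f(x)=f(x\circ g)$ equals both $(\Pi f)(x)$ and
$(\Pi f)(x\circ g)$.
\end{proof}

\subsection{Examples.}\label{SS:examples}
(i) An i.i.d.\ field is invariant under $\SL_d(\Z)$. So is a Haar random
polynomial $\Z^d\to\T$ of degree at most $k$, and so is any field obtained
from it by independent sampling.

(ii) Suppose that $\Gamma$ preserves a nondegenerate integral quadratic form
$Q$. Let $\alpha$ be irrational and let $P\colon\Z^d\to\T$ be a Haar random
affine map. The field $\alpha Q(v)+P(v)$ is $\Gamma$-invariant and totally
ergodic. So weak mixing cannot be replaced by total ergodicity in the Main
Theorem.

(iii) Let $\g\in\SL_2(\Z)$ be hyperbolic. Its transpose preserves many
singular, nonatomic, symmetric measures on $\T^2$. A Gaussian field with
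such a spectral measure is weakly mixing and $\g$-invariant, but not i.i.d.

\section{Sums of orbit points}

In Sections 4 and 5 the measure $\mu$ is positive and satisfies
\eqref{E:two}. Fix $v\in\Z^d$ with $v>0$, and a smooth function $\chi\geq0$
with compact support in $(0,\infty)$. For a row $u\geq0$ with
$N=1/|u|\geq1$ define a measure on $B(CN)$ by
$$
\rho_u=\sum_{n\geq0}\bbE\big[\chi(u\g_nv)\,\delta_{\g_nv}\big].
$$
Its mass is $O(1)$, because $u\g_nv$ at least doubles at each step. It is
essential that the next bound loses no factor $N^{o(1)}$.

\begin{proposition}\label{P:fourier}
There is $r\in\N$ such that
$\int_{\T^d}|\hat\rho_u|^{2r}\lesssim N^{-d}$ uniformly in $u$.
\end{proposition}
\begin{proof}
{\bf Step 1.} We may assume that $N$ is large. Only times
$n\asymp\log N$ then contribute, and
$$
\hat\rho_u(\zeta)=\sum_{n\asymp\log N}\int_\R\hat\chi(t)\,
\bbE\,e\big((\zeta+tu)\g_nv\big)\,dt.
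$$
The range $|t|>N^{1/2}$ is negligible, and in the remaining range
$|tu|\leq N^{-1/2}$. So Theorem \ref{T:BFLM} gives $c_0\in(0,1/2)$ with the
following property. If $2\leq Q\leq N^{c_0}$, and $\zeta$ is at distance more
than $N^{-c_0}$ from all rational points with denominator at most $Q$, then
\begin{equation}\label{E:minor}
|\hat\rho_u(\zeta)|\lesssim Q^{-c}\log N.
\end{equation}

Fix a small $\theta<c_0/4$ and put $\sigma=4/\theta+3$. By \eqref{E:minor},
$|\hat\rho_u(\zeta)|\lesssim N^{-c}$ unless $\zeta=a/q+\beta$, where $a/q$ has
exact denominator $q\leq N^{1/\sigma}$ and $|\beta|\leq N^{-c_0}$. For such
$\zeta$ we claim that
\begin{equation}\label{E:major}
|\hat\rho_u(\zeta)|\lesssim\max(q,N|\beta|)^{-c}.
\end{equation}
Granting this, for large $r$ the integral is
$$
\lesssim N^{-2cr}+\sum_qq^d\int_{\R^d}\max(q,N|\beta|)^{-2cr}\,d\beta
\lesssim N^{-d}.
$$

{\bf Step 2.} To prove \eqref{E:major} we may assume that the maximum is
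large. For large $K\leq N$ let $\tau$ be the first time with
$|u\g_\tau|\geq1/K$. Then $\|\g_\tau\|\asymp N/K$, and
$$\hat\rho_u(\zeta)=\bbE\,\hat\rho_{u\g_\tau}(\zeta\g_\tau)$$
by the Markov property. The point $(a/q)\g_\tau$ still has exact denominator
$q$. We apply \eqref{E:minor} at scale $\asymp K$.

If $N|\beta|<q^{4/\theta}$, take $K=q^\sigma$ and $Q=q-1$. Then
$|\beta\g_\tau|\lesssim q^{-3}$. So $\zeta\g_\tau$ is at distance
$\gtrsim q^{-2}$ from the rational points with denominator at most $Q$. We
get the bound $q^{-c}\log q$, which suffices.

Otherwise define $K$ by $K^{1-\theta}=N|\beta|$, and take $Q=K^{\theta/4}$.
Then $q\leq Q$, $K\leq N^{1-c_0/2}$ and $|\beta\g_\tau|\lesssim K^{-\theta}$.
The direction of $\g_\tau v$ is within $O((K/N)^c)$ of $\xi$, and this is much
smaller than $K^{-\theta}$ if $\theta$ is small enough. By \eqref{E:holder},
$|\beta\g_\tau|\gtrsim K^{-2\theta}$ outside an event of probability
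$O(K^{-c\theta})$. Distinct rational points with denominator at most $Q$ are
$K^{-\theta/2}$ apart. So outside this event $\zeta\g_\tau$ is at distance
$\gtrsim K^{-2\theta}$ from all of them, and \eqref{E:minor} gives the claim.
\end{proof}

By Parseval's identity the integral equals $\|\rho_u^{*r}\|_2^2$, which is
monotone in the measure. So every measure $\nu\lesssim\rho_u$ on $\Z^d$, and
its reflection, satisfies
\begin{equation}\label{E:spread}
\int|\hat\nu|^{2r}=\|\nu^{*r}\|_2^2\lesssim N^{-d},\qquad
\sup_n\nu^{*2r}(n)\lesssim N^{-d}.
\end{equation}
We will use only finitely many pairs $(v,\chi)$, and we take one $r$ for all
of them.

\section{Propagation}

\subsection{The equation.}\label{SS:equation}
A finite set $F\subset\Z^d$ with $|F|\geq2$ is a \emph{chain} if one of
$\pm(v-v')$ is positive whenever $v\neq v'$ are in $F$. Fix a chain, and let
$p$ be the difference between its largest and smallest elements. Choose
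$C_0$ so that $ugp\leq C_0up$ for all $u\geq0$ and all $g$ in the support of
$\mu$. Fix also $a>0$, and put $\psi(t)=\max(-1,\min(1,t/a))$.

Let $j\leq L$ be integers and $N=2^L$. Take a row $u\geq0$ with
$1/N\leq up\leq C_0/N$, and take $h\in[-3,5)$. We call $h+uy$ the
\emph{height} of $y$, and we consider the slab
$$S=\{y\in\Z^d:\ 0\leq h+uy<3\}.$$

A \emph{prefix} is a word $w=g_1\cdots g_n$ stopped at the first time that
$uwp\geq2^{j-L}$. For large $j$ its length is between $cj$ and $j$, so its
probability is at least $c^j$. Continue the walk from $w$ up to the first
time that $u\g p\geq1$. Let $\nu_w$ be the conditional law of the resulting
matrix $\g$, restricted to the event $u\g p<2$.

A \emph{tuple} is a family $G=(G_v)_{v\in F}$ of functions
$\Z^d\to[-1,1]$. For a tuple $G$ that vanishes off $S$, and real functions
$b_v$ on $\Z^d$, put
\begin{align*}
\D_v^wG(y)&=\int\prod_{v'\neq v}G_{v'}\big(y+\g(v'-v)\big)\,d\nu_w(\g),\\
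\Err(y)&=\max_{v,w}\big|G_v(y)-{\bf 1}_S(y)\,
\psi\big(\D_v^wG(y)-b_v(y)\big)\big|.
\end{align*}
Write $\|f\|_R=N^{-d}\sum_{y\in B(RN)}|f(y)|$. For tuples take the maximum
over $v$.

\begin{proposition}\label{P:propagation}
There are $j$ and $R_0$, depending only on $\mu$ and $F$, with the following
property. For every $R\geq R_0$ and every sufficiently small $\delta>0$ there
is $\e>0$ such that the following holds for all $k,A$ and all large $L$.

To each tuple $G'$ one can attach a set $\C(G')$ of at most $N^C$ tuples. The
set does not depend on $u$, $h$ or the $b_v$, and $C$ does not depend on $L$
or $G'$. Suppose that $G$ vanishes off $S$, that each $b_v$ is
$(k,A)$-anti-uniform on every translate of $[N]^d$, and that
$$\|G-G'\|_{R_0}\leq\delta,\qquad\|\Err\|_{2R}\leq\e.$$
Then $\|G-G''\|_R\leq\delta$ for some $G''\in\C(G')$.
\end{proposition}

The same $\delta$ appears in the hypothesis and in the conclusion, so the
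proposition can be iterated indefinitely.

\subsection{Ordering the cells.}
Partition $\Z^d$ into cubes of side about $\kappa N$, where $\kappa$ is a
small constant. A \emph{cell} is a cube that meets $S$. A cell $Q$
\emph{follows from} a family of cells if, for some prefix $w$, the family
covers all points of $S$ of the form
$$y+\g(v'-v),\qquad y\in Q\cap S,\quad v\neq v',\quad\g\in\mathrm{supp}\,\nu_w.$$
A cell is \emph{reached} from a family if it is obtained by repeatedly
adjoining cells that follow.

\begin{lemma}\label{L:cells}
There are $j,\kappa,R_0$, depending only on $\mu$ and $F$, such that for
$R\geq R_0$ the following holds. Every cell meeting $B(RN)$ follows from
cells that are reached from those contained in $B(R_0N)$. Only cells
contained in $B(2RN)$ are used.
\end{lemma}
\begin{proof}
Let $\g\in\mathrm{supp}\,\nu_w$ and $v\neq v'$. The change of height
$s=u\g(v'-v)$ satisfies $c_1\leq|s|\leq2$ for a constant $c_1>0$. Put
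$\sigma_w=wp/(Nuwp)$, a bounded vector. Since $w$ contracts the positive
cone,
\begin{equation}\label{E:slope}
\g(v'-v)/N=s\,\sigma_w+O(e^{-cj}).
\end{equation}

Divide $[0,3]$ into consecutive intervals $I_1,\dots,I_m$ of length at most
$c_1/4$. Let $l$ be a unit row orthogonal to $u$. The rows $l-tNu$, $t\in\R$,
have norm at least $1$. So by \eqref{E:holder} the random variable
$l\xi/(Nu\xi)$ lies in any interval of length $\eta$ with probability
$O(\eta^c)$. Hence there is a constant $c_2>0$, independent of $j$, such that
for large $j$ we can find prefixes $w_1,\dots,w_m$ with
$$l\sigma_{w_{i+1}}-l\sigma_{w_i}\geq c_2.$$

Let $\phi$ be the convex function on $[0,3]$ with $\phi(0)=0$ and slope
$l\sigma_{w_i}$ on $I_i$. If $t\in I_i$, $t+s\in[0,3]$ and $|s|\geq c_1$, then
$$\phi(t+s)-\phi(t)-s\,l\sigma_{w_i}\geq\tfrac34c_1c_2.$$
Define $P(y)=ly/N-\phi(h+uy)$ on $S$. In each cell $Q$ fix a point
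$y_Q\in S$, and assign to $Q$ the prefix $w_i$ for which $y_Q$ has height in
$I_i$. The function $P$ is $O(1/N)$-Lipschitz. So if $j$ is large and $\kappa$
is small, \eqref{E:slope} shows that $Q$ follows from cells $Q'$ with
\begin{equation}\label{E:drop}
P(y_{Q'})\leq P(y_Q)-\tfrac14c_1c_2,\qquad|y_{Q'}-y_Q|\lesssim N.
\end{equation}

Let $\pi$ be the orthogonal projection onto the kernel of $u$. Suppose that
$\varrho N<|\pi y_Q|\leq(\varrho+1)N$, and let $l$ point in the direction of
$\pi y_Q$. Iterate \eqref{E:drop} a bounded number of times, keeping $l$
fixed. Since $\phi$ is bounded, we find that $Q$ is reached from cells $Q'$
at distance $O(N)$ from $Q$ with $ly_{Q'}\leq(\varrho-1)N$. If $\varrho$
exceeds a suitable constant, these cells satisfy
$$|\pi y_{Q'}|^2\leq\big((\varrho-1)^2+C\big)N^2\leq\varrho^2N^2.$$
On $S$ we have $|y-\pi y|\lesssim N$. So induction on $\varrho$ shows that all
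cells meeting $B((R+C)N)$ are reached, if $R_0$ is large. Every cell meeting
$B(RN)$ follows from these.
\end{proof}

\subsection{Proof of Proposition \ref{P:propagation}.}
Here constants may depend on $R$ and $a$, but not on $\delta$ or $\e$. We
first regard $u$ and $h$ as known, and we replace $G'$ by ${\bf 1}_SG'$. The
\emph{error} of an approximation on a cell is $N^{-d}$ times its $\ell^1$
distance from $G$ on that cell.

Suppose that $Q$ follows, with prefix $w$, from cells in $B(2RN)$ on each of
which we have an approximation $G'$ with error at most $\delta$. Let
$\Delta=G-G'$ on these cells and $\Delta=0$ elsewhere. Thus $|\Delta_v|\leq2$
and $\|\Delta_v\|_1\lesssim\delta N^d$. On $Q\cap S$, substitute $G'+\Delta$
in $\D_v^wG$ and expand the product. The image of $\nu_w$ under
$\g\mapsto\g(v'-v'')$ satisfies \eqref{E:spread} for all $v'\neq v''$. There
are three kinds of terms.

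The term without $\Delta$ is known.

A term linear in $\Delta$ has the form $\mathsf{A}\Delta_{v'}$, where
$\mathsf{A}\colon\ell^2(\Z^d)\to\ell^2(Q\cap S)$ is a known operator. Its
kernel is dominated by that of convolution with a measure $\nu$ satisfying
\eqref{E:spread}. Hence
$$\mathrm{tr}\,(\mathsf{A}\mathsf{A}^*)^r\leq|Q|\,\|\nu^{*r}\|_2^2\lesssim1.$$
So $\mathsf{A}$ has bounded norm and only $O(\e^{-2r})$ singular values
exceeding $\e$. Since $\|\Delta_{v'}\|_2\lesssim N^{d/2}$, the term lies
within error $O(\e)$ of a known set whose size is bounded in terms of $\e$.

A term with at least two factors $\Delta$ has $\ell^1$ norm
$\lesssim\langle|\Delta_{v'}|,\nu*|\Delta_{v''}|\rangle$, for another measure
$\nu$ satisfying \eqref{E:spread}. Define $s$ by $2/s=1+1/2r$. The
inequalities of H\"older and Hausdorff--Young bound this quantity by
$$
\|\hat\nu\|_{2r}\|\Delta_{v'}\|_s\|\Delta_{v''}\|_s\lesssim
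N^{-d/2r}(\delta N^d)^{1+1/2r}=\delta^{1+1/2r}N^d.
$$
We discard these terms.

By Lemma \ref{L:net}, the function $b_v$ on $Q$ is within error $\e$ of one
of $N^C$ known functions. Insert these approximations in
${\bf 1}_S\psi(\D_v^wG-b_v)$. We obtain $N^C$ candidates for $G$ on $Q$, one
of which has error
$$O\big(\delta^{1+1/2r}+\e\big).$$
Let $n_0=O(1)$ bound the number of cells in $B(2RN)$. If $\delta$ is small and
then $\e$ is small, this error is at most $\delta/n_0$.

Use this step for each cell adjoined in Lemma \ref{L:cells}, and then once
more for each cell meeting $B(RN)$. There are boundedly many steps. So we get
$N^C$ candidates, one of which satisfies $\|G-G''\|_R\leq\delta$.

The construction depends on $(u,h)$ only through the set $S\cap B(2RN)$, the
prefixes and their measures $\nu_w$, and a bounded list of cells and
prefixes. The set and the measures are determined by the signs of $N^C$
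affine functions of $(u,h)\in\R^{d+1}$, since the words involved have length
at most $L+1$. There are $N^{C'}$ sign patterns. Take the union of the
candidates over all possibilities. \qed

\section{The structure theorem}

The main step is the following result. Its proof occupies Sections
\ref{SS:space}--\ref{SS:end}.

\begin{theorem}\label{T:key}
Let $\mu$ be positive and let $\lambda$ be $\mu$-strongly stationary. Let
$F\subset\Z^d$ be finite and $f_v\in\F$ for $v\in F$. If $\Pi f_o=0$ for some
$o\in F$, then $\int\prod_{v\in F}T^vf_v\,d\lambda=0$.
\end{theorem}

Suppose not. We may assume \eqref{E:two}, and also that $|F|\geq2$,
$|f_v|\leq1$ and the integral is positive. By strong stationarity the integral
equals
$$\bbE\int\prod_{v\in F}T^{\g_nv}f_v\,d\lambda$$
for every $n$. The rows of $\g_n$ are nearly parallel. By \eqref{E:holder} for
the transposed walk, $\g_nF$ is therefore a chain with probability tending to
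$1$. So we may assume that $F$ is a chain. Let $p$ be as in Section
\ref{SS:equation}.

\subsection{The past of the walk.}\label{SS:space}
The following construction resembles the suspension used by Benoist and Quint
in \cite{BQ1}. On the compact space
$\Lambda^{\Z^d}\times\{\theta\geq0:\theta p=1\}$ consider the Markov chain
$$(x,\theta)\mapsto\big(x\circ g,\ \theta g/(\theta gp)\big).$$
Averaging the iterates of $\lambda\times\delta_\theta$, we get a stationary
measure that projects to $\lambda$ and is invariant under shifts of $x$. Let
$(x_n,\theta_n,g_n)_{n\in\Z}$ be the corresponding two-sided chain, with
$x_n=x_{n-1}\circ g_n$.

Multiply its law by Lebesgue measure in $t\in\R$ and by Haar measure in
$h\in\R/8\Z$. Put $u_0=2^t\theta_0$ and $u_n=u_{n-1}g_n$ for all $n$. This
infinite measure is invariant under the time shift of $(x_n,u_n,g_n)$. The
numbers $u_np$ increase from $0$ to $\infty$, at least doubling at each step.
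Let
$$\Omega=\{u_{-1}p<1\leq u_0p\}.$$
This set contains $\{0\leq t<1\}$, and $t$ is bounded on it. We normalize the
measure to a probability on $\Omega$.

For an integer $L\geq0$ let $\tau_L\leq0$ be the first time with
$u_np\geq2^{-L}$, and put $W_L=g_{\tau_L+1}\cdots g_0$. Let $\B_L$ be generated
by $h$ and the variables $(x_{\tau_L+i},u_{\tau_L+i},g_{\tau_L+i})$, $i\leq0$.
These $\sigma$-algebras decrease. A function is a \emph{tail function} if it
is measurable for $\B_\infty=\bigcap_L\B_L$. Each $f\in\F$ defines a tail
function $f(x_0)$, since $f(x_n)$ does not depend on $n$.

Moving the origin of time to $\tau_L$ maps $\Omega$ onto
$\{u_{-1}p<2^{-L}\leq u_0p\}$ and preserves the measure. This has two
consequences. Given $\B_L$, the steps after $\tau_L$ are independent with law
$\mu$. Also, the law of $x_{\tau_L}$ is at most $C\lambda$.

Let $T^y$ act on $\Omega$ as follows. It shifts $x_0$ by $y$ and the other
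$x_n$ accordingly, it adds $u_0y$ to $h$, and it fixes all $g_n$ and $u_n$.
This action preserves the measure. Put
$$T_L^y=T^{W_L^{-1}y},\qquad f^L(y)=f\circ T_L^y.$$
Thus $T_L^y$ shifts $x_{\tau_L}$ by $y$ and adds $u_{\tau_L}y$ to $h$. It
preserves $\B_{L'}$ for $L'\leq L$. For such $L'$ we have
\begin{equation}\label{E:levels}
f^{L'}(y)=f^L(wy),\quad\text{where}\quad w=W_LW_{L'}^{-1},\quad
\|w\|\asymp2^{L-L'}.
\end{equation}

Let $\A$ be the space of real tail functions $b$ with the following property:
for some $k$ and $A$, almost surely $b^L$ is $(k,A)$-anti-uniform on $[2^L]^d$
for every $L$. By invariance the same then holds on all translates. Let
${\bf s}$ be the indicator of $\{h\in[0,3)\}$.

\begin{lemma}\label{L:orthogonal}
The function ${\bf s}f_o$ is orthogonal to $\A$.
\end{lemma}
\begin{proof}
It suffices to treat $f=e(nh/8)f_o$ with $n\in\Z$. Then $f^L$ is $f_o^L$ times
a linear phase. So for $b\in\A$,
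$$
|\bbE fb|=\Big|\bbE\avg_{y\in[2^L]^d}f^L(y)b^L(y)\Big|\leq
A\,\bbE\|f_o^L\|_{U^k(2^L)}.
$$
The right side tends to $0$ by (Z3), since the law of $x_{\tau_L}$ is at most
$C\lambda$.
\end{proof}

\subsection{An extremal problem.}
Let $\iota$ be the indicator of $\{u_0p<2\}=\{0\leq t<1\}$. Consider families
$\varphi=(\varphi_v)_{v\in F}$ of real tail functions with
$|\varphi_v|\leq{\bf s}$ and $\varphi_o\perp\A$. Put
$$
\Psi(\varphi)=\bbE\Big[\iota\prod_v\varphi_v\circ T^v\Big]-
\frac a2\sum_v\|\varphi_v\|_2^2.
$$

The family $({\bf s}f_v)$ is admissible by Lemma \ref{L:orthogonal}. On
$\{\iota=1\}$, the variable $x_0$ has law $\lambda$ and is independent of $t$,
and the integral of $\prod_v{\bf s}\circ T^v$ over $h$ equals $(3-2^t)/8$. So
for this family the first term of $\Psi$ is a positive multiple of
$\int\prod_vT^vf_v\,d\lambda$. We can therefore fix $a>0$ so small that
$V=\sup\Psi>0$.

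Let $\delta>0$ be small. Take $j$ and $R_0$ from Proposition
\ref{P:propagation}, and let $R$ be $2R_0$ times the maximum of $\|w^{-1}\|$
over $w\in\{\mathrm{Id}\}\cup\mathrm{supp}\,\mu$. Take the corresponding $\e$,
and let $\eta<V/2$ be much smaller than $\e$ and $\delta$. Choose $\varphi$ with
$\Psi(\varphi)\geq V-\eta$. Then
\begin{equation}\label{E:large}
\|\varphi_o\|_1\geq V/2.
\end{equation}
For $L\leq\infty$ put
$$D_{v,L}=\bbE\Big(\iota\prod_{v'\neq v}\varphi_{v'}\circ T^{v'-v}\,\Big|\,\B_L\Big).$$

\begin{lemma}\label{L:euler}
There are $b_v\in\A$ with
$\|\varphi_v-{\bf s}\psi(D_{v,\infty}-b_v)\|_2^2\leq4\eta/a$ for all $v$.
\end{lemma}
\begin{proof}
For tail functions $f$ with $|f|\leq{\bf s}$, and $b\in\A$, put
$$J(f,b)=\bbE\big[f(D_{v,\infty}-b)-af^2/2\big].$$
As a function of $\varphi_v$ alone, $\Psi$ equals $J(\varphi_v,0)$ plus a
constant. The maximum of $J(\cdot,b)$ is attained at
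$f_b={\bf s}\psi(D_{v,\infty}-b)$, and
$$J(f_b,b)-J(f,b)\geq\tfrac a2\|f-f_b\|_2^2.$$
This proves the lemma for $v\neq o$, with $b_v=0$.

For $v=o$ apply the minimax theorem on the weakly compact convex set of
functions $f$. It gives
$$\inf_{b\in\A}J(f_b,b)=\max_{f\perp\A}J(f,0)\leq J(\varphi_o,0)+\eta.$$
Since $J(\varphi_o,0)=J(\varphi_o,b)$ for $b\in\A$, any $b$ that comes within
$\eta$ of the infimum will do.
\end{proof}

\subsection{The extremal functions have small entropy.}
\begin{lemma}\label{L:entropy}
For all large $L$, and $\ell=\lfloor2^{L/2}\rfloor$, there is a nonrandom set
$\C\subset[-1,1]^\ell$ with $\log|\C|=O(L^2)$ and
$$\bbE\dist\big((\varphi_o^L(ip))_{i\in[\ell]},\C\big)\leq C_1\delta.$$
The constant $C_1$ depends only on $\mu$ and $F$.
\end{lemma}
\begin{proof}
{\bf Step 1.} Represent $h$ in $[-3,5)$. At level $L$ we use the notation of
Section \ref{SS:equation}, with $u=u_{\tau_L}$, the tuple
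$G^L_v={\bf 1}_S\varphi_v^L$, and the functions $b_v^L$. Call the resulting
error function $\Err^L$. All these objects are $\B_L$-measurable.

If $y\in S$, the points $y+\g(v'-v)$ have height in $(-2,5)$, and there
$G^L=\varphi^L$. So on the event that the word between $\tau_L$ and
$\tau_{L-j}$ is the prefix $w$, we have
$$D_{v,L-j}\circ T_L^y=\D_v^wG^L(y).$$
This event has conditional probability at least $c^j$ given $\B_L$. Hence for
$L\geq L_0$ we have $\Err^L(y)\lesssim Z^*\circ T_L^y$, where
$$
Z=\sup_{L\geq L_0-j}\sum_v\big|\varphi_v-{\bf s}\psi(D_{v,L}-b_v)\big|,\qquad
Z^*=\sup_L\bbE(Z|\B_L).
$$
By reverse martingale convergence and Lemma \ref{L:euler}, we can fix $L_0$ so
large that $\|Z\|_2\lesssim\sqrt{\eta/a}$. By Doob's inequality,
$\|Z^*\|_2\lesssim\sqrt{\eta/a}$.

{\bf Step 2.} The sets $O_L=W_L^{-1}B(2R2^L)$ depend only on $T$-invariant
data. By \eqref{E:levels}, the union of the sets $O_L+O_{L'}-O_{L'}$ over
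$L'\leq L$ lies in $W_L^{-1}B(CR2^L)$. So it has $O(|O_L|)$ elements. The
Vitali covering argument and transference therefore give the weak type $(1,1)$
maximal inequality for ergodic averages over the sets $O_L$. Apply it to
$Z^*$. If $\eta$ was chosen small enough, then with probability at least
$1-\delta$,
\begin{equation}\label{E:good}
\|\Err^L\|_{2R}\leq\e\quad\text{for all }L\geq L_0.
\end{equation}

{\bf Step 3.} We construct nonrandom sets $\C_L$ such that, on the event
\eqref{E:good}, $G^L$ is within $\delta$ of $\C_L$ in the norm $\|\cdot\|_R$ of
level $L$. For $L=L_0$ take any finite $\delta$-net.

There is at most one step between $\tau_L$ and $\tau_{L-1}$. So
$G^{L-1}(y)=G^L(wy)$ for some $w\in\{\mathrm{Id}\}\cup\mathrm{supp}\,\mu$. If
$G''\in\C_{L-1}$ approximates $G^{L-1}$, then by the choice of $R$,
$$\|G^L-G''\circ w^{-1}\|_{R_0}\leq\delta.$$
By Proposition \ref{P:propagation} we can take for $\C_L$ the union of all the
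sets $\C(G''\circ w^{-1})$. Thus $\log|\C_L|=O(L^2)$.

On a ball $B(c2^L)$ we have $|u_{\tau_L}y|\leq1$, and hence $G^L=\varphi^L$.
Let $\C$ consist of the restrictions of the $o$-components of members of
$\C_L$ to the segments $\{y+ip:i\in[\ell]\}$ with $y\in B(c2^{L-1})$. The field
$\varphi_o^L$ has the same law on all these segments. Averaging over $y$
proves the lemma.
\end{proof}

\subsection{From orbit points to generic directions.}\label{SS:end}
Fix a large $L$, and let $L_*>L$ and $N=2^{L_*-L}$. Given $\B_{L_*}$, take $2r$
independent copies $w_i$ of the word between $\tau_{L_*}$ and $\tau_L$. Put
$$n_i=w_ip,\qquad n=n_1+\dots+n_{2r}.$$
The conditional law of $n_i$ depends only on $u_{\tau_{L_*}}$. It is dominated
by $\rho_u$ for $u=2^Lu_{\tau_{L_*}}$, $v=p$, and a function $\chi\geq1$ on
$[1,C_0]$. By \eqref{E:spread}, the conditional law $\varpi$ of $n$ is supported
in $B(CN)$ and is bounded by $CN^{-d}$.

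Consider the field
$$Y(z)=\varphi_o^{L_*}(z_1n_1+\dots+z_{2r}n_{2r}),\qquad z\in\Z^{2r}.$$
It is stationary. By \eqref{E:levels}, along each axis it has the law of
$(\varphi_o^L(ip))_i$. This uses the fact that $\varphi_o$ is a tail function.

So if $L$ is large, Lemmas \ref{L:entropy} and \ref{L:sampling} apply, with
$\delta'=C_1\delta$ in the latter. They predict $\varphi_o$ from the rounded
values $\varphi_o^{L_*}(in)$, $i\in I$. Averaging the prediction over $n$, we
get a $\B_{L_*}$-measurable function $\bar\varphi$ with $|\bar\varphi|\leq1$,
$$
\|\varphi_o-\bar\varphi\|_1\leq C_2\delta,\qquad
\bar\varphi^{L_*}(y)=\sum_n\varpi(n)\,
\Phi\Big(\big([\varphi_o^{L_*}(y+in)]_{\delta'}\big)_{i\in I}\Big).
$$
Here $C_2$ depends only on $\mu$ and $F$.

The function $\Phi$ is a sum of at most $(3/\delta')^{2\ell}$ products of
bounded functions of one variable. By \eqref{E:levels} and Lemma \ref{L:dual},
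$\bar\varphi^{L'}$ is $(k,A)$-anti-uniform on $[2^{L'}]^d$ for every
$L'\leq L_*$. The parameters $k$ and $A$ depend on $L$ and $\delta$, but not on
$L_*$ or $L'$.

Let $b$ be a weak limit point of $\bar\varphi$ in $L^2$ as $L_*\to\infty$. It
is a tail function. Anti-uniformity at a given level is a closed convex
condition, and so is the bound on the distance from $\varphi_o$. Hence
$b\in\A$ and $\|\varphi_o-b\|_1\leq C_2\delta$. Since $\varphi_o\perp\A$,
\eqref{E:large} gives
$$V^2/4\leq\|\varphi_o\|_2^2=\bbE\,\varphi_o(\varphi_o-b)\leq C_2\delta.$$
This is false for small $\delta$, and Theorem \ref{T:key} is proved. \qed

\subsection{Conditional independence.}
\begin{theorem}\label{T:structure}
Let $\lambda$ be $\mu$-strongly stationary for a positive $\mu$. Let $Y_v$ be
the conditional law of $x(v)$ given $\cZ$. Then the field $Y$ generates $\cZ$,
and given $Y$ the coordinates $x(v)$ are independent with laws $Y_v$. In
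particular, part (i) of the Main Theorem holds.
\end{theorem}
\begin{proof}
By Lemma \ref{L:F}, Theorem \ref{T:key} and telescoping,
$$\int\prod_{v\in F}T^vf_v\,d\lambda=\int\prod_{v\in F}T^v\Pi f_v\,d\lambda,
\qquad f_v\in\F.$$
Apply this with $f_v=f'_v(x(0))f''_v(Y_0)$, where $f'_v$ and $f''_v$ are bounded
and real. These functions lie in $\F$, and
$\Pi f_v=f''_v(Y_0)\int f'_v\,dY_0$. This gives the conditional independence.

Consequently $x$ has the law of $(\Phi(Y_v,U_v))_v$, where $U$ is an
independent i.i.d.\ uniform field and $\Phi(m,U_0)$ has law $m$. So the system
is relatively weakly mixing over $Y$. Since $\cZ$ is distal, $Y$ generates
$\cZ$. Now (Z2) describes the ergodic components of $Y$. If $\lambda$ is weakly
mixing, then $\cZ$ is trivial and the field is i.i.d.

A $\Gamma$-invariant field is $\mu$-strongly stationary for the measure of
Lemma \ref{L:positive}. In this case (Z1) gives $Y_0(x\circ\g)=Y_0(x)$ for all
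$\g\in\Gamma$, so $Y$ is $\Gamma$-invariant.
\end{proof}

\section{Arbitrary systems}

\subsection{Characteristic factors.}
\begin{theorem}\label{T:averages}
Let $\mu$ be positive and let $F\subset\Z^d$ be finite. For bounded functions
$f_v$ on any $\Z^d$-system,
$$
\lim_{n\to\infty}\frac1n\sum_{i=1}^n\bbE\,\Big|\int\prod_{v\in F}T^{\g_iv}f_v-
\int\prod_{v\in F}T^{\g_iv}\Pi f_v\Big|=0.
$$
\end{theorem}
In particular, a weakly mixing system is mixing of all orders, in density,
along the walk.
\begin{proof}
We may assume that the $f_v$ take values in $[-1,1]$ and that $\Pi f_o=0$ for
some $o$. Passing to the product system and using (Z3), we can drop the
absolute value. Splitting $i$ into residue classes, we can assume
\eqref{E:two}. Suppose that the averages converge to a nonzero number along a
subsequence.

{\bf Step 1.} Choose $x$ at random in the system and $i$ uniformly in $[n]$.
Consider the field
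$$y\mapsto\big(f_v(T^{\g_iy}x)\big)_{v\in F}.$$
A limit $\lambda$ of its laws along the subsequence is $\mu$-strongly
stationary. This is the analogue of the majorization argument of \cite{FK2}
and \cite{Fr}. By Theorem \ref{T:key}, the $o$-coordinate at the origin is not
orthogonal to $\cZ_k$ in $\lambda$, for some $k$.

{\bf Step 2.} Fix $p\in\Z^d$ with $p>0$, and a row $u\geq0$ with $up=1$. Almost
surely $\log_2(u\g_ip)/i$ tends to a constant $\alpha>0$. Choose $s$ uniformly
in $[0,\alpha n]$. Given $s$, run infinitely many independent walks, each until
$u\g p\geq2^s$. Call the results $\g^{(1)},\g^{(2)},\dots$. Pass to a limit of
the laws of the arrays
$$
f_o\big(T^{\g^{(1)}y_1+\g^{(2)}y_2+\cdots}x\big),\qquad
(y_j)\in\bigoplus_{j\geq1}\Z^d.
$$
We get a system with commuting $\Z^d$-actions $T_1,T_2,\dots$ and a coordinate
function $f$.

Each step increases $\log_2(u\g_ip)$ by at least $1$. So, up to an error of
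mass $o(1)$, the law of $\g^{(j)}$ dominates a constant multiple of the law of
$\g_i$ in Step 1. It follows that the projection of $f$ on $\cZ_k(T_j)$ is
nonzero. Its norm does not depend on $j$.

{\bf Step 3.} By (Z1), each of these projections preserves the range of every
other, so they commute. For the joint spectral measure of $f$ they are
infinitely many events of the same positive measure. Some $2r$ of these events
intersect in a set of positive measure, where $r$ is as in \eqref{E:spread}.
By symmetry we may take the first $2r$.

By (Z4) and (Z1), $f$ is then not orthogonal to some Host--Kra factor of the
single transformation $T_*=T_1^p\cdots T_{2r}^p$. Hence there is an integer
vector $h$, with all the sums $\omega\cdot h$ distinct, such that
$$\int\prod_\omega T_*^{\omega\cdot h}f\neq0.$$
This integral is a limit of averages of
$\int\prod_\omega T^{(\omega\cdot h)m}f_o$, where
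$m=\g^{(1)}p+\dots+\g^{(2r)}p$. Given $s$, the law of $m$ is supported in
$B(C2^s)$ and is bounded by $C2^{-ds}$, by \eqref{E:spread}. So the limit is
zero by (Z3), a contradiction.
\end{proof}

\subsection{Nilsystems.}
We use the following result from \cite{BQ3}.

\begin{theorem}[{\bf Benoist and Quint}]\label{T:BQ}
Let $\Delta$ be a lattice in a Lie group $\mathcal G$. Consider a finitely
supported random walk on $\mathcal G$ whose support generates, in the adjoint
representation, a Zariski dense subsemigroup of a connected semisimple group
without compact factors. Then every orbit closure in $\mathcal G/\Delta$ is a
single orbit of its stabilizer and carries an invariant probability measure.
The Ces\`aro averages of the laws of the walk converge to this measure.
\end{theorem}

\begin{lemma}\label{L:nil}
Suppose that the support of $\mu$ generates a Zariski dense subsemigroup of
$\SL_d$. Let $x$ be a point of a $\Z^d$-nilsystem. Then the Ces\`aro averages of
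the laws of $(T^{\g_iy}x)_{y\in\Z^d}$ converge. There is $q\in\N$ such that the
limit law, restricted to $q\Z^d$, is invariant under all the dilations
$y\mapsto jy$, $j\in\N$.
\end{lemma}
\begin{proof}
The nilsystem embeds in a nilmanifold $G/\Delta_0$ with $G$ connected and
simply connected (\cite{Le}). Then $T^yx=\pi(y)\Delta_0$, where $\pi$ belongs to
the group $P$ of polynomial maps $\R^d\to G$ adapted to the lower central
series. The Lie algebra of $P$ is
$$\bigoplus_{i\geq0}\mathrm{Sym}^i(\R^d)^*\otimes\mathfrak g_i,\qquad
\mathfrak g_0=\mathfrak g_1=\mathfrak g.$$
The maps that send $\Z^d$ into $\Delta_0$ form a lattice $P(\Z)$ (see
\cite{GT2} for these notions).

Apply Theorem \ref{T:BQ} to $\mathcal G=\SL_d(\R)\ltimes P$ and
$\Delta=\SL_d(\Z)\ltimes P(\Z)$, with steps $g_i^{-1}$. The laws of
$\pi\circ\g_i$ in $P/P(\Z)$ converge in the Ces\`aro sense. The limit is an
average of the invariant measures on finitely many compact orbits
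$H(\pi\circ\g)P(\Z)$, with $\g\in\SL_d(\Z)$. Here $H$ is a connected subgroup of
$P$ normalized by the support of $\mu$, and hence by $\SL_d(\R)$. The symmetric
powers are irreducible and pairwise nonisomorphic. So the Lie algebra of $H$ is
graded by degree, and dilations act on $H$ as automorphisms.

The group $\Delta\cap\pi^{-1}(\SL_d\ltimes H)\pi$ projects onto a Zariski dense
subgroup of $\SL_d$. So its Zariski closure, which is defined over $\Q$,
contains a Levi subgroup of $\mathcal G$ defined over $\Q$. By the conjugacy of
Levi subgroups (\cite{Mo}), this subgroup is $\rho^{-1}\SL_d\,\rho$ for some
$\rho\in P(\Q)$. Its conjugate by $\pi$ is a Levi subgroup of $\SL_d\ltimes H$,
so it equals $\eta\,\SL_d\,\eta^{-1}$ for some $\eta\in H$. Thus
$\eta^{-1}\pi\rho^{-1}$ commutes with $\SL_d$, and is therefore a constant map
$c$.

We have $\pi=\eta c\rho$, and by changing $c$ we may assume that $\rho(0)=1$.
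Since $\rho$ is rational, $\rho(q\Z^d)\subset\Delta_0$ for some $q$. So on
$q\Z^d$ each of the orbits above restricts to the same compact $H$-orbit,
namely that of the constant sequence $c\Delta_0$. Dilations preserve this orbit
and normalize the action of $H$. Hence they preserve its unique invariant
probability measure.
\end{proof}

\subsection{Multiple recurrence.}
\begin{theorem}\label{T:recurrence}
Let $\mu$ be positive, with support generating a Zariski dense subsemigroup of
$\SL_d$. In an ergodic $\Z^d$-system the limit
$$\lim_{n\to\infty}\frac1n\sum_{i=1}^n\bbE\int\prod_{v\in F}T^{\g_iv}f_v$$
exists for all finite $F$ and all bounded $f_v$.

Moreover, for $\delta>0$ and $m\in\N$ there is $c(\delta,m)>0$ with the
following property. For every set $A$ of measure at least $\delta$ there is
$q\in\N$ such that, for all $F$ with $|F|=m$,
$$
\lim_{n\to\infty}\frac1n\sum_{i=1}^n\bbE\int\prod_{v\in F}T^{q\g_iv}{\bf 1}_A
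\geq c(\delta,m).
$$
\end{theorem}
\begin{proof}
By Theorem \ref{T:averages} and (Z2), it suffices to prove convergence for
continuous functions on a nilsystem. There it follows from Lemma \ref{L:nil}
and dominated convergence.

The multidimensional Szemer\'edi theorem (\cite{FK1}) gives $J\in\N$ and
$c_0>0$, depending only on $\delta$ and $m$, such that
\begin{equation}\label{E:FK}
\avg_{j\in[J]}\int\prod_{i=1}^mS_i^jf\geq c_0
\end{equation}
for all commuting measure preserving $S_1,\dots,S_m$ and all $f$ with
$0\leq f\leq1$ and $\int f\geq\delta/2$. Choose a continuous function $f$ on a
nilfactor with $0\leq f\leq1$, $\int f\geq\delta/2$ and
$\|f-\Pi{\bf 1}_A\|_1\leq c_0/4m$.

For $x$ in the nilfactor let $\lambda_x$ be the Ces\`aro limit of the laws of
the fields $z(y)=f(T^{\g_iy}x)$. The measure $\lambda=\int\lambda_x\,dx$ is
shift invariant. By Lemma \ref{L:nil} there is $q$ such that $\lambda_x$ is
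dilation invariant on $q\Z^d$ for all $x$ outside a set of measure $c_0/4$.
Hence, for every $F$ with $|F|=m$,
$$
\int\prod_{v\in F}z(qv)\,d\lambda\geq
\avg_{j\in[J]}\int\prod_{v\in F}z(jqv)\,d\lambda-\frac{c_0}4\geq\frac{3c_0}4,
$$
by \eqref{E:FK} for the shifts by $qv$. By Theorem \ref{T:averages}, the limit
for ${\bf 1}_A$ is at least $c_0/2$.
\end{proof}

Part (iii) of the Main Theorem follows from Theorem \ref{T:recurrence}, Lemma
\ref{L:positive}, and the ergodic form of Furstenberg's correspondence
principle.

\begin{thebibliography}{BFLM}

\bibitem[BQ1]{BQ1} Y. Benoist, J.-F. Quint, Mesures stationnaires et ferm\'es
invariants des espaces homog\`enes, \emph{Ann. of Math.} 174 (2011).

\bibitem[BQ2]{BQ3} Y. Benoist, J.-F. Quint, Stationary measures and invariant
subsets of homogeneous spaces (III), \emph{Ann. of Math.} 178 (2013).

\bibitem[BQ3]{BQ} Y. Benoist, J.-F. Quint, \emph{Random walks on reductive
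groups}, Springer, 2016.

\bibitem[BB]{BB} M. Bj\"orklund, K. Bulinski, Twisted patterns in large subsets
of $\Z^N$, \emph{Comment. Math. Helv.} 92 (2017).

\bibitem[BFLM]{BFLM} J. Bourgain, A. Furman, E. Lindenstrauss, S. Mozes,
Stationary measures and equidistribution for orbits of nonabelian semigroups on
the torus, \emph{J. Amer. Math. Soc.} 24 (2011).

\bibitem[CS]{CS} R. Cullman, S. Skinner, Primitive averages, directional
expansivity, and quantitative twisted recurrence for ergodic $\Z^d$-actions,
arXiv:2606.13166.

\bibitem[FM]{FM} M. Fr\k{a}czyk, S. Machado, $\mathrm{ASL}_n(\Z)$ invariant
random subsets of $\Z^n$, arXiv:2605.16921.

\bibitem[Fr]{Fr} N. Frantzikinakis, The structure of strongly stationary
systems, \emph{J. Anal. Math.} 93 (2004).

\bibitem[FH]{FH} N. Frantzikinakis, B. Host, The logarithmic Sarnak conjecture
for ergodic weights, \emph{Ann. of Math.} 187 (2018).

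\bibitem[FK1]{FK1} H. Furstenberg, Y. Katznelson, An ergodic Szemer\'edi theorem
for commuting transformations, \emph{J. Anal. Math.} 34 (1978).

\bibitem[FK2]{FK2} H. Furstenberg, Y. Katznelson, A density version of the
Hales--Jewett theorem, \emph{J. Anal. Math.} 57 (1991).

\bibitem[Go]{Go} W. T. Gowers, Decompositions, approximate structure,
transference, and the Hahn--Banach theorem, \emph{Bull. Lond. Math. Soc.} 42
(2010).

\bibitem[GT1]{GT1} B. Green, T. Tao, Linear equations in primes, \emph{Ann. of
Math.} 171 (2010).

\bibitem[GT2]{GT2} B. Green, T. Tao, The quantitative behaviour of polynomial
orbits on nilmanifolds, \emph{Ann. of Math.} 175 (2012).

\bibitem[GTZ]{GTZ} B. Green, T. Tao, T. Ziegler, An inverse theorem for the
Gowers $U^{s+1}[N]$-norm, \emph{Ann. of Math.} 176 (2012).

\bibitem[Gr]{Gr} J. Griesmer, \emph{Ergodic averages, correlation sequences, and
sumsets}, Ph.D. thesis, Ohio State University, 2009.

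\bibitem[HS]{HS} W. He, N. de Saxc\'e, Linear random walks on the torus,
\emph{Duke Math. J.} 171 (2022).

\bibitem[HK]{HK} B. Host, B. Kra, Nonconventional ergodic averages and
nilmanifolds, \emph{Ann. of Math.} 161 (2005).

\bibitem[JM]{JM} A. Jamneshan, S. Machado, The non-ergodic Host--Kra--Ziegler
structure theorem for $\Z^d$-actions via measurable selections,
arXiv:2601.09553.

\bibitem[Je]{Je} E. Jenvey, Strong stationarity and de Finetti's theorem,
\emph{J. Anal. Math.} 73 (1997).

\bibitem[Le]{Le} A. Leibman, Pointwise convergence of ergodic averages for
polynomial sequences of translations on a nilmanifold, \emph{Ergodic Theory
Dynam. Systems} 25 (2005).

\bibitem[Mo]{Mo} G. D. Mostow, Fully reducible subgroups of algebraic groups,
\emph{Amer. J. Math.} 78 (1956).

\bibitem[TZ]{TZ} T. Tao, T. Ziegler, Concatenation theorems for
anti-Gowers-uniform functions and Host--Kra characteristic factors,
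\emph{Discrete Anal.} 2016:13.

\end{thebibliography}

\end{document}
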